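# Splitting and non-splitting of solvable groups definable in o-minimal structures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Edmundo's structure theorem for definable solvable groups leaves open the Peterzil–Steinhorn problem: is every torsion-free abelian definable group a direct product of one-dimensional definable subgroups? We give an explicit counterexample over the reals. We also show that, in one o-minimal structure, classifying these groups contains the problem of classifying pairs of matrices. In the other direction, we prove that splitting holds in $\mathbb R_{\rm an,exp}$, and that every torsion-free group definable there is definably isomorphic to a group of triangular matrices.

## 1. Introduction

"Definable" allows parameters, and $\mathbb G_a$ is the additive group of the field.

Edmundo's main theorem [E, Theorem 5.12] decomposes a solvable group definable in an o-minimal structure into definably compact pieces, one-dimensional groups, and torsion-free groups $V_i$ definable over real closed fields. It shows that $V_i/Z(V_i)$ is definably linear. It also shows that $Z(V_i)$ is an extension of a product of one-dimensional groups by a group $Z_i$, which is an iterated extension of copies of $\mathbb G_a$.

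The theorem does not say whether these extensions split, or whether $V_i$ itself is definably linear. The first question is the splitting problem of Peterzil and Steinhorn [PSte]. Edmundo's finer description [E, Corollary 5.14] assumes a positive answer.

### Previous results

The best results I know are the following.

* Over $\mathbb R$, torsion-free abelian definable groups split after passing to the Pfaffian closure ([E, Corollary 5.10], using [S] and [PSS]).
* Peterzil and Starchenko [PSta] proved splitting in $\mathbb R_{\rm an}$ and certain polynomially bounded expansions of it. They also proved that a torsion-free group definable in an o-minimal field is definably diffeomorphic to affine space.
* Conversano, Onshuus and Starchenko [COS] proved that every torsion-free definable group has a chain of definable normal subgroups with one-dimensional torsion-free quotients. Over $\mathbb R$, such a group is isomorphic *as a Lie group* to a group of real triangular matrices.
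* The decompositions in [CP] and [C] isolate the maximal normal torsion-free definable subgroup, but do not decide whether its abelian subgroups split.

### New results

**Theorem A.** *Let $E(x)=\int_0^x e^{t^2}dt$ and $c(x,y)=E(x+y)-E(x)-E(y)$. The o-minimal structure $(\mathbb R_{\rm an,exp},c)$ does not define $E$. In this structure, the group law*
$$(a,x)*(b,y)=(a+b+c(x,y),\,x+y)$$
*on $\mathbb R^2$ is an abelian extension of $\mathbb G_a$ by $\mathbb G_a$ with exactly one definable subgroup of dimension one. So the Peterzil–Steinhorn problem has a negative answer.*

A *nilpotent module* is a finite-dimensional real vector space with linear operators $X_1,X_2,\dots$ such that all but finitely many words in the $X_i$ act as zero.

**Theorem B.** *There is an o-minimal expansion $\mathcal S$ of $\mathbb R_{\rm an,exp}$ with the following property. For every nilpotent module $V$ there are an $\mathcal S$-definable group $U_V$ and a group isomorphism $\Phi_V:U_V\to(V,+)$ such that:*

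1. *$U_V$ is an iterated definable extension of $\dim V$ copies of $\mathbb G_a$.*
2. *The definable subgroups of $U_V$ are exactly the preimages of the submodules of $V$.*
3. *The definable homomorphisms $U_V\to U_{V'}$ are exactly the maps $\Phi_{V'}^{-1}\psi\Phi_V$ with $\psi$ a module homomorphism.*
4. *Every definable homomorphism $U_V\to GL_m(\mathbb R)$ kills $\Phi_V^{-1}(\sum_iX_iV)$.*

Here are two examples, in which the unlisted operators are zero.

* Let $X_1$ be a nilpotent Jordan block of size $n\ge2$ and let $X_2=tX_1$, $t\in\mathbb R$. We get continuum many $n$-dimensional groups, no two definably isomorphic. Each has exactly $n+1$ definable subgroups and no faithful definable linear representation.
* Let $X_1,X_2,X_3$ kill the first summand of $\mathbb R^m\oplus\mathbb R^m$ and map the second to the first by matrices $I,P,Q$. Two of the resulting groups are definably isomorphic exactly when the pairs $(P,Q)$ are simultaneously conjugate.

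So Edmundo's groups $Z_i$ are wild in general, and $V_i/Z(V_i)$ cannot be replaced by $V_i$ in his theorem. In $\mathbb R_{\rm an,exp}$, however, both improvements hold.

**Theorem C.** *In $\mathbb R_{\rm an,exp}$:*

1. *Every torsion-free abelian definable group is definably isomorphic to some $(\mathbb R^n,+)$.*
2. *Every torsion-free definable group is definably isomorphic to an $\mathbb R_{\exp}$-definable group of upper triangular matrices.*
3. *Every continuous homomorphism between torsion-free definable groups is definable.*

*Hence every definable solvable group has a definable normal subgroup that is definably isomorphic to a triangular group and has compact quotient.*

The structures in Theorems A and B lie between $\mathbb R_{\rm an,exp}$ and its Pfaffian closure. Splitting therefore holds at both ends and fails in between.

### Method

We axiomatize the expansion of $\mathbb R_{\rm an,exp}$ by incomplete gamma functions. The axioms show that, in a nonstandard model, $E$ can be changed by a nonzero additive map without changing the theory. Such a change leaves $c$ fixed, so Padoa's method gives Theorem A.

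The embedding argument follows the pattern of [DMM1], and Lemma 4 adapts Ax's argument with differential forms [Ax]. Polynomially bounded structures generated by solutions of differential equations with divergent expansions were studied, by other methods, in [RSS].

## 2. Preliminaries

Let $L$ consist of $<$ and a symbol for every $\mathbb R_{\rm an}$-definable function $\mathbb R^n\to\mathbb R$, $n\geq 0$. Let $T$ be the $L$-theory of $\mathbb R$. It is o-minimal and universally axiomatized, and it eliminates quantifiers. Every unary $\mathbb R_{\rm an}$-definable function has a convergent Puiseux expansion at $\pm\infty$, so $T$ is polynomially bounded.

For models $A\subseteq B$ of $T$, we write $A\langle b\rangle$ for the generated substructure. Independence, bases and the rank $\operatorname{rk}(B/A)$ refer to definable closure.

In any model, $\mathcal O$ is the convex hull of $\mathbb R$. We write $a\preceq b$ if $a\in\mathcal Ob$, $a\asymp b$ if $a\preceq b\preceq a$, and $a\prec b$ if $b\not\preceq a$. In particular $a\prec b$ implies $b\ne0$.

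A *$T$-derivation* of $B$ is a map $\delta:B\to B$ with $\delta F(z)=\sum_i\frac{\partial F}{\partial z_i}(z)\,\delta z_i$ for every $\emptyset$-definable $C^1$ function $F$ on an open set.

We use four known facts.

**(F1)** [DMM1, §3] Let $y\notin A$. If for each $a\in A$ the element $y-a$ is $\asymp$ to an element of $A$, then every element of $A\langle y\rangle$ is $\asymp$ to an element of $A$.

**(F2)** [DL, §2], [D, §§1, 5] Let $\mathcal V$ be a convex subring of $B$. Its residue field $\bar B$ is canonically a model of $T$. Suppose $z\in\mathcal V^n$ and $F$ is a $\emptyset$-definable continuous function whose domain is open and contains $\bar z$. Then $F(z)$ is defined, lies in $\mathcal V$, and has residue $F(\bar z)$. For $A\subseteq B$ of finite rank, the image $\bar A$ of $A\cap\mathcal V$ is a submodel and $\operatorname{rk}(\bar B/\bar A)\le\operatorname{rk}(B/A)$.

**(F3)** [FK, §2] The $T$-derivations of $B$ form a $B$-vector space closed under commutators. The kernel of a $T$-derivation is a submodel. A $T$-derivation of $A$ extends uniquely to $B$ with any prescribed values on a basis of $B$ over $A$.

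**(F4)** [DS, Theorem B] Let $\mathcal R$ be a polynomially bounded o-minimal expansion of the real field that has field of exponents $\mathbb Q$ and defines $\exp|_{[0,1]}$. Then $\operatorname{Th}(\mathcal R,\exp)$ is axiomatized by $\operatorname{Th}(\mathcal R)$ and Ressayre's axioms. These say that $\exp$ is an isomorphism from the ordered additive group onto the positive multiplicative group, that it extends the restricted exponential, and that $\exp x>x^n$ for $x>n^2$.

### The functions

Let $J=\mathbb Q\cap(0,1)$. For $\alpha\in J$ put
$$f_\alpha(x)=\int_0^x|t|^{-\alpha}e^{|t|}\,dt .$$
This function is odd. Termwise integration shows that its restrictions to bounded intervals are $\mathbb R_{\rm an}$-definable. The structure
$$\mathcal P=(\mathbb R_{\rm an,exp},(f_\alpha)_{\alpha\in J})$$
is a reduct of the Pfaffian closure of $\mathbb R_{\rm an}$, so it is o-minimal [S].

Let $h_\alpha(x)=e^{-x}f_\alpha(x)$ for $x\ge1$, and $h_\alpha(x)=0$ otherwise. Then $h_\alpha'+h_\alpha=x^{-\alpha}$ for $x>1$. Put
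$$p_{\alpha,n}(x)=\sum_{k<n}(\alpha)_k\,x^{-\alpha-k},\qquad(\alpha)_k=\alpha(\alpha+1)\cdots(\alpha+k-1).$$
Then
$$p_{\alpha,n}'+p_{\alpha,n}-x^{-\alpha}=-(\alpha)_n\,x^{-\alpha-n}.\tag{1}$$
L'Hôpital's rule, applied to $e^x(h_\alpha-p_{\alpha,n})$, gives $h_\alpha-p_{\alpha,n}=o(x^{-n})$ at $+\infty$.

Let $x$ be a positive infinite element of a model of $T$. Call $y$ an **$\alpha$-value at $x$** if $y-p_{\alpha,n}(x)\preceq x^{-n}$ for all $n$.

Call a family of pairs $(\alpha_j,x_j)$, with $\alpha_j\in J$, **separated over $A$** if:

* the pairs are distinct;
* each $x_j$ is positive and lies outside $A+\mathcal O$;
* $x_i-x_j\in\mathcal O$ only when $x_i=x_j$.

## 3. Independence of $\alpha$-values

Let $A\subseteq B$ be models of $T$. A $T$-derivation $\partial$ of $B$ is **moderate over $A$** if $\partial A=0$ and
$$\partial g/g\prec\partial u\qquad\text{for all }g\in B^\times\text{ and }u\in B\setminus(A+\mathcal O).$$
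In particular $\partial u\neq0$ for such $u$. Nonzero multiples of a moderate derivation are moderate.

**Lemma 1.** *If $b\notin A$, the $T$-derivation of $A\langle b\rangle$ with $\partial A=0$ and $\partial b=1$ is moderate over $A$.*

*Proof.* Let $u\notin A+\mathcal O$ and $g\neq0$. By exchange, $A\langle b\rangle=A\langle u\rangle$. So $\partial u\ne0$, and $g=F(u)$ and $\partial g=F'(u)\partial u$ for some $A$-definable $F$.

Suppose $|F'(u)|>r|F(u)|$ for a real $r>0$. Then $F$ is $C^1$ and $|F'|>r|F|>0$ on an interval around $u$ with endpoints in $A\cup\{\pm\infty\}$. Since $u\notin A+\mathcal O$, this interval has infinite length.

By transfer and definable choice, there are an $\mathbb R_{\rm an}$-definable family $(F_s)_{s>0}$ and a definable function $t(s)$ such that $F_s$ is $C^1$ and $|F_s'|>r|F_s|>0$ on $[t(s),t(s)+s]$. The definable function $Q(s)=F_s(t(s)+s)/F_s(t(s))$ then satisfies $Q(s)+1/Q(s)\ge e^{rs}$. This contradicts polynomial boundedness. ∎

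In Lemmas 2 and 3, $x\in B$ is positive infinite, $y$ is an $\alpha$-value at $x$ in an extension of $B$, and **$B$ contains no $\alpha$-value at $x$**. Write $p_n=p_{\alpha,n}(x)\in B$.

**Lemma 2.** *Every element of $B\langle y\rangle$ is $\asymp$ to an element of $B$. Every $B$-definable set containing $y$ contains $p_n$ for all large $n$. For each $B$-definable function $F$ there is $N$ such that, for all $n>N$,*
$$F(p_n)\asymp F(y),\quad F'(p_n)\asymp F'(y)\preceq x^NF(y),\quad F(y)-F(p_n)\preceq x^{-n}F'(y).\tag{2}$$
*In particular, for each $z\in B\langle y\rangle$ there is $z^*\in B$ with $z-z^*\preceq z/x$.*

*Proof.* No $a\in B$ is an $\alpha$-value at $x$. So $y-a\succ x^{-n}$ for some $n$, and then $y-a\asymp p_n-a$. The first assertion now follows from (F1).

By o-minimality it also follows that any $B$-definable set containing $y$ contains $I_N=[y-x^{-N},y+x^{-N}]$ for some $N$. We have $p_n\in I_N$ for $n>N$.

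Either $F(y)=0$, or $d/k<|F(y)|<kd$ for some $d\in B$ and some integer $k\geq 1$. Both are $B$-definable conditions on $y$, and the same applies to $F'$. Hence, for large $N$, the function $F$ is $C^1$ on $I_N$, with $F(t)\asymp F(y)$ and $F'(t)\asymp F'(y)$ there. The mean value theorem gives (2). ∎

**Lemma 3.** *Suppose also that $\partial$ is a $T$-derivation of $B$, moderate over $A$, and that $x\notin A+\mathcal O$. Then its extension to $B\langle y\rangle$ with $\partial y=(x^{-\alpha}-y)\partial x$ is moderate over $A$.*

*Proof.* Write an element of $B\langle y\rangle$ as $F(y)$, where $F(t)=\Psi(e,t)$, the function $\Psi$ is $\emptyset$-definable, and $e$ is an independent tuple from $B$. The tuple $(e,y)$ is independent. So $\Psi$ is $C^2$ near $(e,y)$, and hence near $(e,p_n)$ for large $n$. Consider the $B$-definable function
$$G(t)=\sum_i\frac{\partial\Psi}{\partial e_i}(e,t)\,\partial e_i+F'(t)(x^{-\alpha}-t)\,\partial x .$$
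The chain rule and (1) give, for large $n$,
$$\partial(F(y))=G(y),\qquad \partial(F(p_n))-G(p_n)\preceq x^{-n}F'(p_n)\,\partial x,\tag{3}$$
$$G'(y)=\partial(F'(y))-F'(y)\,\partial x.\tag{4}$$
Choose $N$ so that (2) holds for both $F$ and $G$. Below, $n$ is sufficiently large.

*Step 1: $\partial z\prec z\,\partial x$ for every nonzero $z=F(y)$.* Moderateness on $B$ gives $\partial(F(p_n))\prec F(p_n)\partial x\asymp z\,\partial x$. The error term in (3) is $\preceq x^{N-n}z\,\partial x$. Hence $\partial z\asymp G(p_n)\prec z\,\partial x$.

*Step 2: approximation of derivatives.* Apply Step 1 to $F'(y)$ and use (4). This gives $G'(y)\asymp F'(y)\partial x$, which also holds when $F'(y)=0$. By (2) for $G$,
$$F'(y)\,\partial x\preceq x^N\partial(F(y)).\tag{5}$$
So the error term in (3) is $\preceq x^{N-n}G(y)$. Since $G(p_n)\asymp G(y)$, we obtain
$$\partial(F(p_n))\asymp\partial(F(y)).\tag{6}$$

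*Step 3: moderateness.* Suppose $u=F(y)$ and $g=H(y)\neq0$ satisfy $\partial u\preceq\partial g/g$. We must show $u\in A+\mathcal O$. By (2) and (6) for $F$ and $H$,
$$\partial(F(p_n))\preceq\partial(H(p_n))/H(p_n).$$
Moderateness on $B$ gives $F(p_n)\in A+\mathcal O$. By (5) and Step 1,
$$F'(y)\partial x\preceq x^N\partial g/g\prec x^N\partial x.$$
Hence $u-F(p_n)\preceq x^{-n}F'(y)\preceq1$, and $u\in A+\mathcal O$. ∎

**Lemma 4.** *Let $\partial$ be a $T$-derivation of $B$, moderate over $A$. Let $m\ge1$, and let $x_j,y_j\in B$ for $1\le j\le m$. Suppose $(\alpha_j,x_j)_j$ is separated over $A$ and $\partial y_j=(x_j^{-\alpha_j}-y_j)\partial x_j$ for all $j$. Then $\operatorname{rk}(B/A)\ge m+1$.*

*Proof.* Suppose the rank is at most $m$. Since $A\subseteq\ker\partial\subseteq A+\mathcal O$, we may replace $A$ by $\ker\partial$.

Let $\mathcal D$ be the space of $T$-derivations of $B$, and $\mathcal D_A$ the subspace of those killing $A$. By (F3), $\dim_B\mathcal D_A\le m$. The following is also a consequence of (F3):

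> $(*)$ If $a\notin\mathbb R$ and $\delta z=w\,\delta a$ for all $\delta\in\mathcal D$, then $z=F(a)$ and $w=F'(a)$ for some $\emptyset$-definable $F$.

Indeed, if $z\notin\mathbb R\langle a\rangle$, then some $\delta$ kills $a$ but not $z$.

Define linear forms on $\mathcal D$ by
$$\omega_j(\delta)=\delta y_j+(y_j-x_j^{-\alpha_j})\,\delta x_j .$$
They all vanish at $\partial\neq0$, so their restrictions to $\mathcal D_A$ are linearly dependent. Take a shortest relation and renumber, so that
$$\theta=\sum_{j=1}^rg_j\omega_j$$
vanishes on $\mathcal D_A$, with $g_1=1$ and all $g_j\ne0$. Then $\omega_2,\dots,\omega_r$ are linearly independent on $\mathcal D_A$.

Direct calculation gives
$$\delta(\omega_j(\varepsilon))-\varepsilon(\omega_j(\delta))-\omega_j([\delta,\varepsilon])=\omega_j(\delta)\,\varepsilon x_j-\omega_j(\varepsilon)\,\delta x_j .$$
So if $\omega_1(\delta)=\dots=\omega_r(\delta)=0$, then for every $\varepsilon\in\mathcal D$,
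$$\theta([\delta,\varepsilon])=\delta(\theta(\varepsilon))+\theta(\varepsilon)\,\delta x_1+\sum_{j=2}^r\bigl(g_j\,\delta(x_j-x_1)-\delta g_j\bigr)\omega_j(\varepsilon).\tag{7}$$

*Step 1: the coefficients.* Take $\delta=\partial$ in (7) and let $\varepsilon$ range over $\mathcal D_A$. We obtain
$$\partial g_j/g_j=\partial(x_j-x_1).\tag{8}$$
By moderateness, $x_j-x_1=a_j+s_j$ with $a_j\in A$ and $s_j\in\mathcal O$. If $x_j=x_1$, take $a_j=s_j=0$. Otherwise $a_j\notin\mathcal O$, by separation.

The element $e^{-s_j}$ is given by a restricted analytic function. By (8), $c_j=g_je^{-s_j}$ lies in $\ker\partial=A$.

*Step 2: $\theta=0$ on all of $\mathcal D$.* Suppose $\varepsilon(A)\subseteq A$. Then $[\partial,\varepsilon]\in\mathcal D_A$, so (7) and (8) give
$$\partial(\theta(\varepsilon))=-\theta(\varepsilon)\,\partial x_1.$$
Since $x_1\notin A+\mathcal O$, moderateness forces $\theta(\varepsilon)=0$.

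Extend a basis of $A$ over $\mathbb R$ to a basis of $B$. The coordinate derivations of this basis map $A$ into $A$, so $\theta$ kills them. Any $\delta\in\mathcal D$ agrees on the finitely many elements $x_j,y_j$ with a finite linear combination of coordinate derivations. Hence $\theta(\delta)=0$.

*Step 3: $x_j=x_1$ and $g_j\in\mathbb R$ for all $j\le r$.* Let $\delta\in\mathcal D$. Adding an element of $\mathcal D_A$ changes neither $\delta a_j$ nor $\delta c_j$, and lets us arrange $\omega_2(\delta)=\dots=\omega_r(\delta)=0$. By Step 2, also $\omega_1(\delta)=0$. Now (7) gives $\delta g_j/g_j=\delta(x_j-x_1)$. Therefore
$$\delta c_j=c_j\,\delta a_j\qquad\text{for all }\delta\in\mathcal D.$$

If $a_j\notin\mathcal O$, then $(*)$ gives an $\mathbb R_{\rm an}$-definable $F$ with $F'=F\ne0$ near $+\infty$ or $-\infty$. This contradicts polynomial boundedness. So $x_j=x_1$ and $a_j=0$. Every $\delta$ then kills $g_j=c_j$, so $g_j\in\mathbb R$.

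*Step 4: divergence.* By separation, $\alpha_1,\dots,\alpha_r$ are now distinct. Put $y=\sum_{j\le r}g_jy_j$. The equation $\theta=0$ says
$$\delta y=\Bigl(\sum_{j\le r}g_jx_1^{-\alpha_j}-y\Bigr)\delta x_1\qquad(\delta\in\mathcal D).$$
By $(*)$, some $\mathbb R_{\rm an}$-definable $F$ satisfies $F'+F=\sum_jg_jt^{-\alpha_j}$ near $+\infty$.

This equation has exactly one formal Puiseux solution in $1/t$, namely $\sum_jg_j\sum_k(\alpha_j)_kt^{-\alpha_j-k}$. The $\alpha_j$ are distinct modulo $\mathbb Z$, so the coefficient of $t^{-\alpha_1-k}$ is $(\alpha_1)_k$. The series therefore diverges, whereas the expansion of $F$ converges. ∎

**Proposition 5.** *Let $b\notin A$, $B_0=A\langle b\rangle$ and $B_j=B_{j-1}\langle y_j\rangle$ for $1\le j\le k$. Suppose that $x_j\in B_{j-1}$, that $(\alpha_j,x_j)_{j\le k}$ is separated over $A$, and that $y_j$ is an $\alpha_j$-value at $x_j$. Then $B_{k-1}$ contains no $\alpha_k$-value at $x_k$.*

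*Proof.* We use induction on $k$. Put $B=B_{k-1}$ and $x=x_k$. By the induction hypothesis and Lemmas 1 and 3, $B$ has a $T$-derivation $\partial$, moderate over $A$, such that
$$\partial y_j=(x_j^{-\alpha_j}-y_j)\,\partial x_j\tag{9}$$
for $j<k$. Rescale it so that $\partial x=1$. Then $\partial g\preceq g$ for all $g\in B$.

Suppose the conclusion fails. After changing $y_k$, we may assume $y_k\in B$. Let
$$\mathcal V=\{z\in B:z\preceq x^n\text{ for some }n\},\qquad\mathfrak m=\{z\in B:z\preceq x^{-n}\text{ for all }n\}.$$
The convex ring $\mathcal V$ and its maximal ideal $\mathfrak m$ are stable under $\partial$. By (F2), $\partial$ induces a $T$-derivation $\bar\partial$ of $\bar B=\mathcal V/\mathfrak m$ that kills $\bar A$.

Since $\mathfrak m\subseteq\mathcal O\subseteq\mathcal V$, for $u\in\mathcal V$ we have
$$\bar u\in\mathcal O\iff u\in\mathcal O,\qquad\bar u\in\bar A+\mathcal O\iff u\in A+\mathcal O.\tag{10}$$

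We claim that $\bar\partial$ is moderate over $\bar A$. Let $u\in\mathcal V\setminus(A+\mathcal O)$ and $g\in\mathcal V\setminus\mathfrak m$. Then $1/x=\partial x/x\prec\partial u$, so $\partial u$ is a unit of $\mathcal V$. The element $\partial g/(g\,\partial u)$ is infinitesimal, and so is its residue. This proves the claim.

Let $I=\{j\le k:x_j\in\mathcal V\}$, which contains $k$. By (10), the family $(\alpha_j,\bar x_j)_{j\in I}$ is separated over $\bar A$. Equation (9) passes to $\bar B$ for $j\in I\setminus\{k\}$. It holds in $\bar B$ for $j=k$ too, because by (1), for every $n$,
$$\partial y_k+y_k-x^{-\alpha_k}=(\partial+1)\bigl(y_k-p_{\alpha_k,n}(x)\bigr)-(\alpha_k)_nx^{-\alpha_k-n}\preceq x^{-n}.$$
Lemma 4 now gives $\operatorname{rk}(\bar B/\bar A)\ge|I|+1$.

On the other hand, if $1\le j<k$ and $j\notin I$, then $1/x_j\in\mathfrak m$. The last assertion of Lemma 2 then gives $\bar B_j=\bar B_{j-1}$. By (F2), the step $A\subseteq B_0$ and the $|I|-1$ remaining steps each raise the residue rank by at most one. So $\operatorname{rk}(\bar B/\bar A)\le|I|$, a contradiction. ∎

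## 4. Axiomatization and twisting

Let $L_h=L\cup\{h_\alpha:\alpha\in J\}$, and let $\mathbb R_h$ be the natural $L_h$-structure on $\mathbb R$. Let $T_h$ consist of $T$ and the following universal axioms, for $\alpha\in J$ and $n\ge1$.

* **(H1)** On $(-\infty,n]$, $h_\alpha$ agrees with an $L$-function naming the restriction of the real function $h_\alpha$ to that interval.
* **(H2)** For $|s|\le n$ and $x\ge2n$,
$$h_\alpha(x+s)=e^{-s}\Bigl(h_\alpha(x)+\int_0^se^t(x+t)^{-\alpha}dt\Bigr).$$
* **(H3)** $|h_\alpha(x)-p_{\alpha,n}(x)|\le x^{-n}$ for $x\ge r_{\alpha,n}$, where $r_{\alpha,n}\geq1$ is a real number for which this holds in $\mathbb R_h$.

The integral in (H2) is $x^{-\alpha}$ times a restricted analytic function of $(s,1/x)$. So these are $L_h$-sentences, and they hold in $\mathbb R_h$.

**Theorem 6.** *$T_h$ is complete and eliminates quantifiers. The structure $\mathbb R_h$ is o-minimal and polynomially bounded, with field of exponents $\mathbb Q$.*

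*Proof.* Let $M,M^*\models T_h$, with $M^*$ being $|M|^+$-saturated. Let $A\subseteq M$ be an $L_h$-substructure, $\iota:A\to M^*$ an $L_h$-embedding, and $b\in M\setminus A$. For quantifier elimination it suffices to extend $\iota$ to an $L_h$-substructure containing $b$.

*Construction.* By transfinite recursion, and for as long as possible, choose pairs $(\alpha_\nu,x_\nu)$ forming a family separated over $A$, with
$$x_\nu\in C_\nu:=A\langle b,\ y_\xi:\xi<\nu\rangle,\qquad y_\nu:=h_{\alpha_\nu}(x_\nu).$$
The recursion stops because the pairs are distinct. Let $C$ be the $L$-structure generated by $A$, $b$ and all the $y_\nu$.

By (H3), $y_\nu$ is an $\alpha_\nu$-value at $x_\nu$. Each $x_\nu$ is generated over $A\langle b\rangle$ by finitely many earlier $y_\xi$. By induction on ordinals, every finite set of indices lies in a finite set closed under these dependencies. Proposition 5 therefore shows that $C_\nu$ contains no $\alpha_\nu$-value at $x_\nu$.

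*Extending $\iota$ as an $L$-embedding.* By saturation, extend $\iota$ to $C_0=A\langle b\rangle$. Take unions at limit stages.

Suppose $\iota$ is defined on $C_\nu$, and let $a\in C_\nu$. Since $a$ is not an $\alpha_\nu$-value at $x_\nu$, there is $n$ with $p_{\alpha_\nu,n}(x_\nu)-a\succ x_\nu^{-n}$. By (H3) in $M$ and in $M^*$, both $y_\nu-a$ and $h_{\alpha_\nu}(\iota x_\nu)-\iota a$ have the sign of $p_{\alpha_\nu,n}(x_\nu)-a$. So $y_\nu$ and $h_{\alpha_\nu}(\iota x_\nu)$ realize corresponding cuts. By o-minimality of $T$, we can extend $\iota$ by $y_\nu\mapsto h_{\alpha_\nu}(\iota x_\nu)$. This yields an $L$-embedding $\iota:C\to M^*$.

*Compatibility with the $h_\alpha$.* Let $x\in C$ and $\alpha\in J$. We claim that $h_\alpha(x)\in C$ and $\iota h_\alpha(x)=h_\alpha(\iota x)$.

If $x$ is not positive infinite, use (H1). If it is positive infinite and lies in $A+\mathcal O$, use (H2). In the remaining case, (H2) lets us replace $x$ by $x_\nu$ if $x-x_\nu\in\mathcal O$ for some $\nu$. After this, $(\alpha,x)$ must be one of the chosen pairs, since otherwise the recursion could continue. The claim then holds by construction.

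This proves quantifier elimination. By (H1), $\mathbb R_h$ embeds in every model, so $T_h$ is complete. As a reduct of $\mathcal P$, the structure $\mathbb R_h$ is o-minimal.

Finally, run the construction with $A=\mathbb R$ and $b$ positive infinite. Since $T_h$ is universal and eliminates quantifiers, $C$ is an elementary substructure of $M$. So it contains $F(b)$ for every $\mathbb R_h$-definable function $F$. By Lemma 2 and transfinite induction, every nonzero element of $C$ is $\asymp$ to an element of $\mathbb R\langle b\rangle$, hence to $b^q$ for some $q\in\mathbb Q$. This gives the last assertion. ∎

**Theorem 7 (twisting).** *Let $M$ be an elementary extension of $\mathcal P$. For each $\alpha\in J$, let $\mu_\alpha:M\to\mathbb R$ be an odd function that is constant on each coset of $\mathcal O$. Replace each $f_\alpha$ by $f_\alpha+\mu_\alpha$, keeping the $\mathbb R_{\rm an,exp}$-structure of $M$. The result is again an elementary extension of $\mathcal P$.*

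*Proof.* Each $\mu_\alpha$ vanishes on $\mathcal O$. Put $\tilde h_\alpha(x)=h_\alpha(x)+\mu_\alpha(x)e^{-x}$ for $x\ge1$, and $\tilde h_\alpha(x)=0$ otherwise.

These functions satisfy (H1). They satisfy (H2), because $\mu_\alpha(x+s)=\mu_\alpha(x)$ for $s\in\mathcal O$. They satisfy (H3): nothing changes for finite $x$, and for positive infinite $x$ both $h_\alpha(x)-p_{\alpha,n}(x)$ and $\mu_\alpha(x)e^{-x}$ are $\prec x^{-n}$.

By Theorem 6, the $L$-structure $M$ with the functions $\tilde h_\alpha$ is a model of $\operatorname{Th}(\mathbb R_h)$. The unchanged exponential still satisfies Ressayre's axioms. By (F4), we obtain a model of $\operatorname{Th}(\mathbb R_h,\exp)$. It is an elementary extension, since all reals are named in $L$.

In $(\mathbb R_h,\exp)$, the function $f_\alpha$ is defined as the odd function equal to $e^xh_\alpha(x)$ for $x\ge1$ and to a fixed $L$-function on $[-1,1]$. In the new model this definition gives $f_\alpha+\mu_\alpha$. ∎

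## 5. Proofs of Theorems A and B

Fix a proper elementary extension $M$ of $\mathcal P$. The real vector space $M/\mathcal O$ is nonzero. So we can fix an $\mathbb R$-linear map $\lambda:M\to\mathbb R$ that kills $\mathcal O$, and an element $\xi\in M$ with $\lambda(\xi)=1$.

Recall that a subgroup of $(\mathbb R^n,+)$ definable in an o-minimal expansion of the real field is a linear subspace.

### Proof of Theorem A

We have $E(x)=\frac12f_{1/2}(x|x|)$. So $(\mathbb R_{\rm an,exp},c)$ is a reduct of $\mathcal P$, and is o-minimal.

Define $\mu_{1/2}(x|x|)=2\lambda(x)$, and let the other $\mu_\alpha$ be zero. If $x|x|-y|y|\in\mathcal O$, then $x-y\in\mathcal O$. So Theorem 7 applies, and gives an elementary extension $\tilde M$ of $\mathcal P$ with
$$E^{\tilde M}=E^M+\lambda .$$
Since $\lambda$ is additive, $c^{\tilde M}=c^M$. A formula defining $E$ in $(\mathbb R_{\rm an,exp},c)$ would therefore define the same function in $M$ and $\tilde M$. This contradicts $\lambda\ne0$.

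The map $(a,x)\mapsto(a-E(x),x)$ is a $\mathcal P$-definable isomorphism from $(\mathbb R^2,*)$ onto $(\mathbb R^2,+)$. Hence a one-dimensional definable subgroup is either $\mathbb R\times\{0\}$ or $\{(E(x)+rx,x):x\in\mathbb R\}$ for some real $r$. A subgroup of the second kind would define $E$. ∎

### Proof of Theorem B

*Auxiliary functions.* Let $\phi_1(x)=x$ and $\phi_{n+1}=\sinh\circ\,\phi_n$. Choose an injection $w\mapsto\alpha(w)$ from the nonempty words in $X_1,X_2,\dots$ into $J$. Define odd functions
$$\gamma_\emptyset(x)=x,\qquad\gamma_w=f_{\alpha(w)}\circ\phi_{|w|}\quad(w\ne\emptyset).$$
Since $f_\alpha'(t)\le2\cosh t$ for $|t|\ge1$, we have
$$|f_\alpha(t)-f_\alpha(t')|\le2|\sinh t-\sinh t'|+2f_\alpha(1).$$
Hence in $M$, for every word $w$,
$$\phi_{|w|+1}(x)-\phi_{|w|+1}(x')\in\mathcal O\ \Longrightarrow\ \gamma_w(x)-\gamma_w(x')\in\mathcal O.\tag{11}$$

*The structure.* For each $i$, let $M_i$ be the twist of $M$ given by
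$$\mu_{\alpha(X_iw)}=\lambda\circ\gamma^M_w\circ\phi_{|w|+1}^{-1}\quad\text{for all words }w,$$
with all other $\mu_\alpha$ zero. By (11), Theorem 7 applies. We have
$$\gamma_{X_iw}^{M_i}=\gamma_{X_iw}^M+\lambda\circ\gamma_w^M,\qquad\gamma_v^{M_i}=\gamma_v^M\ \text{ if $v$ does not begin with }X_i.\tag{12}$$

Call a $\mathcal P$-definable set $D$ *invariant* if $D^{M_i}=D^M$ for all $i$. The invariant sets include all $\mathbb R_{\rm an,exp}$-definable sets. They are closed under Boolean operations, products and projections. So they are exactly the definable sets of a structure $\mathcal S$, which is o-minimal because it is a reduct of $\mathcal P$.

*The groups.* Given a nilpotent module $V$, choose a basis $e_1,\dots,e_n$ with $X_ie_j\in\operatorname{span}(e_1,\dots,e_{j-1})$ for all $i,j$. Put
$$\Phi_V(u_1,\dots,u_n)=\sum_{j}\sum_w\gamma_w(u_j)\,we_j .$$
The sum is finite. Its $e_j$-coordinate is $u_j$ plus a function of $u_{j+1},\dots,u_n$ that vanishes at $0$. So $\Phi_V:\mathbb R^n\to V$ is a $\mathcal P$-definable bijection. Let $U_V$ be $\mathbb R^n$ with the group law pulled back from $V$.

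By (12), as maps into $M\otimes_{\mathbb R}V$,
$$\Phi_V^{M_i}=\Theta_i\circ\Phi_V^M,\qquad\Theta_i=1+\lambda\otimes X_i.\tag{13}$$
Since $\lambda\circ\lambda=0$, the map $\Theta_i$ is an additive automorphism, with inverse $1-\lambda\otimes X_i$. So the group law of $U_V$ is invariant, and $U_V$ is $\mathcal S$-definable.

*Part 1.* The set $\mathbb R^j\times\{0\}$ is the preimage of $\operatorname{span}(e_1,\dots,e_j)$, so it is a subgroup. On it, the coordinate $u_j$ is a homomorphism onto $\mathbb G_a$ with kernel $\mathbb R^{j-1}\times\{0\}$.

*Part 2.* The $\mathcal P$-definable subgroups of $U_V$ are the sets $\Phi_V^{-1}(W)$ with $W$ a subspace. By (13), such a set is invariant exactly when every $\Theta_i$ maps $M\otimes W$ onto itself. Since
$$\Theta_i(\xi\otimes v)=\xi\otimes v+1\otimes X_iv,$$
this happens exactly when $X_iW\subseteq W$ for all $i$.

*Part 3.* With the concatenated basis, $\Phi_{V\oplus V'}=\Phi_V\times\Phi_{V'}$. Apply Part 2 to graphs of homomorphisms.

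*Part 4.* Let $\rho:U_V\to GL_m(\mathbb R)$ be a definable homomorphism. Then $\psi=\rho\circ\Phi_V^{-1}$ is a $\mathcal P$-definable homomorphism. It is therefore continuous, and $\psi(v)=e^{Y(v)}$ with $Y$ linear.

No $Y(v)$ has a nonreal eigenvalue, since otherwise $\mathcal P$ would define the sine function. So $\psi(\sum t_je_j)=\prod e^{t_jY(e_j)}$ is $\mathbb R_{\exp}$-definable. Thus both $\psi$ and $\rho$ are invariant, and (13) gives $\psi^M\circ\Theta_i=\psi^M$. Evaluating at $\xi\otimes v$ gives $\psi(X_iv)=1$. ∎

## 6. Proof of Theorem C

In this section "definable" refers to $\mathbb R_{\rm an,exp}$.

Let $\mathbb T$ be the field of logarithmic-exponential series in $x$. Write $\ell_k$ for the $k$-th iterated logarithm of $x$, and $\exp_k$ for the $k$-th iterate of $\exp$. We use the following facts from [DMM2] and [DMM3].

* Every monomial of $\mathbb T$ has finite height. Those of height zero are the $\ell_k^r$ with $r\in\mathbb R$. The others have the form $\ell_k^re^P$, where all monomials of $P$ are $\succ1$ and have smaller height.
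* Every series is bounded in absolute value by some $\exp_kx$.
* The derivation is surjective, has kernel $\mathbb R$, and commutes with infinite sums. If $F\preceq G$ and $G\not\asymp1$, then $F'\preceq G'$. If $F\preceq1$, then $F'\prec1$.
* For $G>\mathbb R$, the substitution $F\mapsto F\circ G$ is an embedding of ordered exponential fields. It commutes with infinite sums and obeys the chain rule.
* The field $\mathcal H$ of definable germs at $+\infty$ embeds in $\mathbb T$, preserving order, $\exp$, derivation and composition. Its image is closed under truncation.

We identify $\mathcal H$ with its image.

Call a monomial *huge* if it is $\succ x^n$ for all $n$. Let $F^\flat$ be the series obtained from $F$ by deleting the terms with huge monomials. It is polynomially bounded. By truncation closure, $F\in\mathcal H$ implies $F^\flat\in\mathcal H$.

**Lemma 8.** *Let $N\ge1$ and $\tau F=F\circ(x+\ell_N)$. Then $F\mapsto F^\flat$ commutes with $\tau$ and with the derivation.*

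*Proof.* Let $\mathbb T^+$ be the set of series each of whose monomials is $\succ x^{-n}$ for some $n$, which may depend on the monomial. It is a ring closed under infinite sums and under passing to subseries.

We claim that every monomial $\mathfrak a$ satisfies
$$\mathfrak a'/\mathfrak a\in\mathbb T^+,\qquad\tau\mathfrak a=d\,\mathfrak b\,(1+\epsilon),$$
for some real $d>0$, some monomial $\mathfrak b$ and some infinitesimal $\epsilon\in\mathbb T^+$.

For height zero, $(\ell_k^r)'/\ell_k^r=r/(\ell_0\cdots\ell_k)$. Also $\tau\ell_k=\ell_k(1+\epsilon_k)$, where $\epsilon_0=\ell_N/x$ and $\epsilon_{k+1}=\log(1+\epsilon_k)/\ell_{k+1}$. These are infinitesimals of $\mathbb T^+$, so the claim holds for $\ell_k^r$.

For $\mathfrak a=\ell_k^re^P$, the monomials of $P$ are $\succ1$, so induction on height gives $P',\tau P\in\mathbb T^+$. Split $\tau P$ into its purely infinite, constant and infinitesimal parts and exponentiate. This proves the claim.

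If $\mathfrak a$ is huge then so is $\mathfrak b$, because $\tau x\asymp x$. So both operators preserve the space of series having only huge monomials. They also preserve the complementary space of polynomially bounded series. ∎

**Proposition 9.** *Let $f:\mathbb R\to\mathbb R$ be $C^1$ near $+\infty$. If $c(x,y)=f(x+y)-f(x)-f(y)$ is definable, then $f$ is definable.*

*Proof.* For a fixed large $y_0$ and all large $x$, we have $f'(x+y_0)=\frac{\partial c}{\partial y}(x,y_0)+f'(y_0)$. So the germ $g$ of $f'$ lies in $\mathcal H$.

Choose $F\in\mathbb T$ with $F'=g$. Choose $N\ge1$ with $|F|\le\exp_Nx$, and put $\ell=\ell_N$. Then $|F\circ\ell|\le x$.

The series $\tau F-F-F\circ\ell$ has the same derivative as the definable germ $c(x,\ell)$, so it lies in $\mathcal H$. Applying $\flat$ and Lemma 8 gives
$$\tau F^\flat-F^\flat-F\circ\ell\in\mathcal H,\qquad q:=(F^\flat)'=g^\flat\in\mathcal H.\tag{14}$$

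Choose $n$ with $q\preceq x^n$. In the Hardy field $\mathcal H$ we then have $q^{(k)}\preceq x^{n-k}$ for all $k$. Taylor's theorem for the real germ $q$ gives
$$R_m:=q(x+\ell)-\sum_{k=0}^m\frac{q^{(k)}\ell^k}{k!}\preceq x^{n-m-1}\ell^{m+1}.$$
Take $m=n+2$ and put
$$W=\tau F^\flat-F^\flat-\sum_{k=1}^m\frac{q^{(k-1)}\ell^k}{k!}.$$
Then $W'=R_m+\ell'R_{m-1}\prec x^{-2}$, so $W\preceq1$.

By (14), $F\circ\ell-W\in\mathcal H$. Composing with $\exp_Nx$, we obtain $\kappa\in\mathcal H$ with $F-\kappa\preceq1$. Hence $g-\kappa'\prec1$. In other words, the real function $(f-\kappa)'$ tends to $0$ at $+\infty$.

We finish with a limit, as in [E, Lemma 5.2]. By the mean value theorem, for every real $y$,
$$f(y)=\lim_{x\to+\infty}\bigl(\kappa(x+y)-\kappa(x)-c(x,y)\bigr).$$
The right side is definable. ∎

### Proof of Theorem C(1)

The one-dimensional case is due to Miller and Starchenko [MS2]. We recall the argument. The group may be taken to be an ordered group $(\mathbb R,<,\oplus)$. An increasing isomorphism $\varphi$ onto $(\mathbb R,+)$ is definable in the Pfaffian closure of $\mathbb R_{\rm an}$ [PSS], and that structure is exponentially bounded [LMS].

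Bounding both $\varphi$ and $\varphi^{-1}$ by an iterated exponential gives $\varphi(\exp_kx)/\varphi(x)\to\infty$ for large $k$. So no definable endomorphism of $(\mathbb R,\oplus)$ eventually bounds $\exp_k$. By the growth dichotomy of [MS1], $\oplus$ is the addition of a definable real closed field. By [OPP], this field is definably isomorphic to $\mathbb R$.

Now let $U$ have dimension $n>1$. By [COS] and induction, there is a definable exact sequence
$$0\to\mathbb R^{n-1}\to U\to\mathbb R\to0.$$
Give $U$ its definable $C^2$ group structure. Choose a definable section $s$, and a one-parameter subgroup $\sigma:\mathbb R\to U$ that is also a section.

The map $f=s-\sigma:\mathbb R\to\mathbb R^{n-1}$ is $C^1$ near $+\infty$. Its coboundary $f(x+y)-f(x)-f(y)$ equals that of $s$, so is definable. By Proposition 9, applied to each coordinate, $f$ is definable. Hence $\sigma$ is definable, and the sequence splits definably. ∎

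### Proof of Theorem C(2) and C(3)

Let $G$ be torsion-free and definable. A one-parameter subgroup of $G$ lies in the centre of its centralizer. This abelian group is definable, by the descending chain condition on definable subgroups. By Part 1 it is definably isomorphic to some $\mathbb R^m$. Continuous homomorphisms $\mathbb R\to\mathbb R^m$ are linear, so every continuous homomorphism $\mathbb R\to G$ is definable.

Take a chain $1=G_0<\dots<G_n=G$ as in [COS]. Choose one-parameter subgroups $\sigma_i:\mathbb R\to G_i$ that map isomorphically onto $G_i/G_{i-1}$. Then
$$(t_1,\dots,t_n)\mapsto\sigma_1(t_1)\cdots\sigma_n(t_n)$$
is a definable bijection $\mathbb R^n\to G$. So a homomorphism $\rho$ from $G$ to a definable group is definable as soon as all the maps $\rho\circ\sigma_i$ are. This proves Part 3.

By [COS], $G$ has a faithful continuous representation $\rho$ by real upper triangular matrices. Each $\rho\circ\sigma_i$ has the form $t\mapsto e^{tY_i}$ with $Y_i$ real triangular, so it is $\mathbb R_{\exp}$-definable. Hence $\rho$ is definable, and its image $\{e^{t_1Y_1}\cdots e^{t_nY_n}:t\in\mathbb R^n\}$ is $\mathbb R_{\exp}$-definable. This proves Part 2.

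For the last assertion, apply Part 2 to the maximal normal torsion-free definable subgroup of a solvable definable group. The quotient by this subgroup is definably compact [E], [CP]. ∎
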